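\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb A}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\LL}{\mathbb L}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sF}{\mathsf F}
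\newcommand{\ee}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Eig}{\operatorname{Eig}}
\newcommand{\Ztop}{Z^{\mathrm{top}}}

\begin{document}

\title[The monodromy conjecture and isolated singularities]{A reduction of the monodromy conjecture to isolated singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The monodromy conjecture predicts that the poles of the local zeta functions of a polynomial give eigenvalues of its Milnor monodromy. We prove that, in every fixed number of variables, the conjecture for isolated singularities implies the conjecture for all polynomials, reduced or not. This holds for the $p$-adic, motivic, Hodge and topological zeta functions. The proof compares the poles and the eigenvalues of $f$ with those of $f^M+h$, where $M$ is highly divisible and $h$ is a general form of large prime degree. The conjecture itself remains open.
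\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

Let $k$ be a subfield of $\CC$, let $n\geq 2$, and let $f\in k[x_1,\dots,x_n]$ be a non-zero polynomial with $f(0)=0$. Suppose first that $k$ is a number field. For a finite place $v$, with valuation ring $\cO_v$, maximal ideal $\mathfrak p_v$ and residue field of order $q$, the integral
\[
\int_{(\mathfrak p_v)^{\times n}}|f(x)|^s\,|dx|
\]
is a rational function of $q^{-s}$, by a theorem of Igusa. Denef and Loeser \cite{DL92,DL98} attached to $f$ geometric counterparts of this integral: the topological zeta function, the motivic zeta function, and the Hodge realization of the latter. We recall them, and the meaning of the word \emph{pole}, in Subsection \ref{ss:zeta}. In the $p$-adic case we always identify a pole with its real part.

Let $\Eig(f)$ be the set of complex numbers which are eigenvalues of the monodromy on the cohomology of the Milnor fibre of $f$ at points of $f^{-1}(0)$ in every neighbourhood of the origin. It contains $1$. Put $\ee(c)=\exp(-2\pi\sqrt{-1}\,c)$.

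\begin{conj}[Monodromy conjecture; Igusa, Denef--Loeser]\label{conj}
If $-c$ is a pole of the local zeta function of $f$ at the origin, then $\ee(c)\in\Eig(f)$. In the $p$-adic case this is asserted for all but finitely many places.
\end{conj}

Accounts of this problem are given in \cite{DenBour,Nic,Veys}. It was proved for $n=2$ by Loeser \cite{Loe}, and it is open in general.

The statement is considerably simpler when the singularity is isolated. In that case the reduced cohomology of the Milnor fibre lies in one degree, and the nearby points contribute only the eigenvalue $1$. Whether a given $\lambda\neq1$ belongs to $\Eig(f)$ is then decided by a single sum of Euler characteristics, through A'Campo's formula \cite{AC}. For a non-isolated singularity, the cohomology is spread over several degrees, and the predicted eigenvalue may occur only at other points of the singular locus. This raises the question whether the conjecture for isolated singularities is weaker than the general one. We show that it is not.

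\subsection{Main results}

We say that $g\in k[x_1,\dots,x_n]$ has an \emph{isolated singularity} if the origin is the only singular point of the scheme $\{g=0\}$. Our first theorem attaches to $f$ a single polynomial of this kind.

\begin{maintheorem}\label{main1}
Let $f$ be as above. There are positive integers $C,D$ and a finite set $\Gamma\subset\QQ$ with the following property. Let $M$ be a positive multiple of $D$, let $P>CM$ be a prime, and let $h\in k[x_1,\dots,x_n]$ be a general form of degree $P$. Then
\[
g=f^M+h
\]
has an isolated singularity. Moreover, let $-\alpha$ be a pole of the motivic, the Hodge or the $p$-adic zeta function of $f$, where in the last case finitely many places, depending on $g$, are excluded. Then:
\begin{enumerate}
\item for some $\gamma\in\Gamma$, the number $-\bigl(\frac{\alpha}{M}+\frac{\gamma}{P}\bigr)$ is a pole of the corresponding zeta function of $g$;
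\item if $\ee\bigl(\frac{\alpha}{M}+\frac{\gamma}{P}\bigr)\in\Eig(g)$ for some $\gamma\in\Gamma$, then $\ee(\alpha)\in\Eig(f)$.
\end{enumerate}
In particular, for these zeta functions, Conjecture \ref{conj} for $g$ implies Conjecture \ref{conj} for $f$.
\end{maintheorem}

For the topological zeta function we need infinitely many perturbations, and we have to move the base point. The conclusion is the same.

\begin{maintheorem}\label{main2}
Fix $n\geq2$, a real number $c_0>0$, and one of the following zeta functions: the motivic one over $k$, the $p$-adic one over a number field $k$, the Hodge one, or the topological one. In the last two cases take $k=\CC$. Then the following are equivalent.
\begin{enumerate}
\item Conjecture \ref{conj} holds for all $f\in k[x_1,\dots,x_n]$.
\item Conjecture \ref{conj} holds for the poles in the interval $(-c_0,0)$ of all $g\in k[x_1,\dots,x_n]$ with an isolated singularity.
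\end{enumerate}
\end{maintheorem}

For $n=3$, the conjecture for all surfaces in $\CC^3$, including non-normal and non-reduced ones, thus follows from the case of normal surfaces. We also obtain the form of the conjecture which concerns the numbers of solutions of congruences.

\begin{cor}\label{cor:global}
Assume the $p$-adic case of Conjecture \ref{conj} for isolated singularities in $n$ variables over all number fields. Let $k$ be a number field and let $f\in k[x_1,\dots,x_n]$ be non-constant. Then, for almost all places $v$ and every pole $-c$ of $\int_{\cO_v^n}|f|^s|dx|$, the number $\ee(c)$ is a monodromy eigenvalue of $f$ at some point of $f^{-1}(0)$.
\end{cor}

\begin{example}\label{ex}
The shift $\gamma$ cannot be omitted. Let $n=2$ and $f=x_2^N$. For $P>MN$, the curve $g=0$ is equisingular to $x_2^{MN}+x_1^P=0$. Its poles are $-1$ and $-\frac1{MN}-\frac1P$. So the pole $-\frac1N$ of $f$ is transferred with $\gamma=1$, and $-\frac1{MN}$ is not a pole for $g$.
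\end{example}

These results are reductions: we do not prove Conjecture \ref{conj} for isolated singularities. They also do not cover zeta functions twisted by a character, or the strong form of the conjecture, which asks that the poles be roots of the Bernstein--Sato polynomial.

\subsection{Related works}

In higher dimension the conjecture has been established class by class. Among isolated singularities, it is known for superisolated surface singularities \cite{ACLM}, for semi-quasihomogeneous singularities \cite{BBV}, and, for the topological zeta function, for L\^e--Yomdin surface singularities \cite{AGGL}. Classes which allow non-isolated singularities include quasi-ordinary polynomials \cite{ACLMqo} and hyperplane arrangements \cite{BMT}, for which Davis and Yang \cite{DY} recently proved the strong form. Other recent results apply to particular poles, namely poles of high order \cite{Est} and the so-called remarkable poles \cite{BSZ}. To our knowledge, no reduction of the general case to the isolated one was available.

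Adding a term of high degree in order to make a singularity isolated is a device of Iomdin \cite{Iom} and L\^e. For a one-dimensional critical locus, Siersma \cite{Sie} computed the resulting monodromy in terms of the horizontal and vertical monodromies. Guibert, Loeser and Merle \cite{GLM} computed the motivic Milnor fibre of $f+u^N$ by separating arcs according to the orders of $f$ and of $u^N$, and we use the same separation. Zeta functions of L\^e--Yomdin singularities are computed in \cite{ACLM,AGGL}. The computation of monodromy on a partial resolution, which we use in Section \ref{s:mon}, is due to Gusein-Zade, Luengo and Melle-Hern\'andez \cite{GZLM}.

\subsection{The strategy and outline of the paper}

The classical perturbation $f+h$ has two defects for our purpose.

The first is that it creates eigenvalues. Along a curve of singular points, the eigenvalues of $f$ get multiplied by $P$-th roots of eigenvalues of the vertical monodromy, and such a product may be the very number that we want to exclude. Replacing $f$ by $f^M$ removes this defect. An eigenvalue $\mu$ of $g$ is now to be compared with the eigenvalue $\mu^M$ of $f$, and a highly divisible $M$ kills the vertical contribution.

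The second is that a pole of $f$ may move or cancel. We cannot follow an individual residue. Instead we show that most coefficients of the zeta function of $g$ in degrees divisible by $M$ yield volumes of sets of arcs on which $f$ has order $a$ and the maximal ideal has order at least $b$. For large $a/b$ this volume is an exponential polynomial in $(a,b)$. The zeta function of $g$ records it on many parallel lines, while the zeta function of $f$ records it on the line $b=1$. An interpolation argument then transfers the pole.

Section \ref{s:prelim} fixes the notation and the choice of $M$ and $P$. Section \ref{s:mon} computes the monodromy of $g$, and Section \ref{s:poles} proves Main Theorem \ref{main1}. The topological zeta function has no such coefficients. In Section \ref{s:top} we treat it as a rational function of $s$, $M$ and $P$, and specialize to $M=0$. Main Theorem \ref{main2} and Corollary \ref{cor:global} are proved in Section \ref{s:end}.

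\section{Settings and Preliminaries}\label{s:prelim}

\subsection{Basic definitions and notations}

We write $\fm=(x_1,\dots,x_n)$. The components $B_l$ of a simple normal crossings (snc) divisor are smooth, but need not be geometrically connected. We put $B_I=\bigcap_{l\in I}B_l$ and $B_I^\circ=B_I\setminus\bigcup_{l\notin I}B_l$. The letter $\chi$ denotes the Euler characteristic of the set of complex points. The push-forward of a constructible function $\varphi$ along a morphism $\rho$ is $\rho_*\varphi(x)=\int_{\rho^{-1}(x)}\varphi\,d\chi$. A form of degree $P$ is \emph{general} if it lies outside a suitable proper Zariski closed subset of the space of such forms. General forms with coefficients in $k$ exist.

\subsection{Zeta functions and their poles}\label{ss:zeta}

We treat three settings at once. Each has a field $\sF$ of characteristic zero, an element $q\in\sF^\times$ which is not a root of unity, an $\sF$-vector space $R$, and an $R$-valued volume.
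\begin{itemize}
\item \emph{Motivic.} Here $q=\LL$, $\sF=\QQ(\LL)$ and $R=K_0(\mathrm{Var}_k)\otimes_{\ZZ[\LL]}\QQ(\LL)$. The volume is the motivic measure on the arcs of $\bA^n_k$ centred at the origin, and $[W]$ is the class of a variety $W$.
\item \emph{Hodge.} This is the image of the motivic setting under the Hodge--Deligne polynomial, with $q=uv$ and $\sF=R=\QQ(u,v)$.
\item \emph{$p$-adic.} Here $q$ is the order of the residue field and $\sF=R=\QQ$. The volume is the Haar measure on $(\mathfrak p_v)^{\times n}$, whose points we also call arcs, and $[W]$ is the number of $\FF_q$-points of the reduction of $W$.
\end{itemize}
In each of them we put
\[
Z_f(T)=\sum_{a\geq1}\vol\{\ord f=a\}\,T^a .
\]
The change of variables formula gives the following expression; see \cite{DL98,DL99} for the motivic case and \cite{Den87,VZ} for the $p$-adic case.

\begin{prop}\label{prop:cv}
Let $\fa,\fb$ be non-zero ideals of $k[x_1,\dots,x_n]$, and let $\rho:W\to\bA^n_k$ be a log resolution of $\fa\fb$ which is an isomorphism outside $V(\fa\fb)$. Write $\fa\cO_W=\cO_W(-\sum a_lB_l)$, $\fb\cO_W=\cO_W(-\sum b_lB_l)$ and $K_{W/\bA^n}=\sum(\nu_l-1)B_l$. Then
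\[
\sum_{a,b}\vol\{\ord\fa=a,\ \ord\fb=b\}\,T^aU^b
=q^{-n}\sum_I[B_I^\circ\cap\rho^{-1}(0)]\prod_{l\in I}\frac{(q-1)q^{-\nu_l}T^{a_l}U^{b_l}}{1-q^{-\nu_l}T^{a_l}U^{b_l}}.
\]
In the $p$-adic setting this holds for almost all places.
\end{prop}

In particular $Z_f\in R\otimes_\sF\sF(T)$. For $c\in\QQ$, we say that $-c$ is a \emph{pole} of $Z_f$ if $Z_f$ has a pole at a point $t\in\overline\sF$ such that $t^b=q^a$ for some integers $a$ and $b>0$ with $a/b=c$. In the motivic setting this notion disregards the $\ZZ[\LL]$-torsion of the Grothendieck ring, if there is any; compare \cite{RV}.

Put $\overline R=R\otimes_\sF\overline\sF$. An \emph{exponential polynomial} is a function $t\mapsto\sum_\xi p_\xi(t)\xi^t$ on $\ZZ$, with finitely many $\xi\in\overline\sF^{\times}$ and $p_\xi\in\overline R[t]$. The $p_\xi$ are determined by the values at large $t$, and we say that $\xi$ \emph{occurs} if $p_\xi\neq0$. If $\sum z_tT^t$ is rational, then by partial fractions $z_t$ agrees with an exponential polynomial for large $t$. It does so for all $t\geq1$ if the rational function has degree at most $0$. A number $\xi$ occurs exactly when there is a pole at $T=\xi^{-1}$, and the order of that pole is $1+\deg p_\xi$.

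We turn to the topological zeta function. Let $u$ be a non-zero function and $\omega$ a non-zero form of top degree on a smooth complex variety, and let $u(x)=0$. Take a proper birational $\rho$ with smooth source, such that $\operatorname{div}(u\circ\rho)=\sum N_lB_l$ and $\operatorname{div}(\rho^*\omega)=\sum(\nu_l-1)B_l$ are supported on one snc divisor. Then
\[
\Ztop_x(u,\omega;s)=\sum_I\chi\bigl(B_I^\circ\cap\rho^{-1}(x)\bigr)\prod_{l\in I}\frac1{\nu_l+N_ls}.
\]
This is independent of $\rho$ \cite{DL92,DL98}, and depends only on the analytic germs of $\operatorname{div}u$ and $\operatorname{div}\omega$ at $x$. For any proper birational $\pi$ with smooth source, the choice of a $\rho$ which factors through $\pi$ gives
\begin{equation}\label{eq:fubini}
\Ztop_x(u,\omega;s)=\int_{y\in\pi^{-1}(x)}\Ztop_y(u\circ\pi,\pi^*\omega;s)\,d\chi .
\end{equation}
We write $\Ztop_{f,x}(s)=\Ztop_x(f,dx;s)$ if $f(x)=0$, and $\Ztop_{f,x}=0$ otherwise. This is a constructible function of $x$.

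\subsection{Nearby cycles}

We use \cite{Dim} as a general reference. Let $u$ be a regular function on a complex variety $W$, let $S\subset W$ be locally closed, and let $u(x)=0$. Let $\CC_S$ be the constant sheaf on $S$, extended by zero. For $\mu\in\CC^\times$, we denote by $\Lambda_\mu(u,S,x)$ the Euler characteristic of the generalized $\mu$-eigenspace of the monodromy on the stalk at $x$ of the nearby cycles of $\CC_S$ along $u$. It has the following standard properties.
\begin{itemize}
\item[(N1)] It is additive in $S$, and depends only on the restriction of $u$ to the closure of $S$.
\item[(N2)] If a proper morphism $\rho:W'\to W$ maps a locally closed subset $S'$ isomorphically onto $S$, then $\Lambda_\mu(u,S,x)=\int_{y\in\rho^{-1}(x)}\Lambda_\mu(u\circ\rho,S',y)\,d\chi$.
\item[(N3)] Let $S=(\CC^\times)^r\times\CC^{r'}\subset\CC^{r+r'}$ and $x=0$, and let $u$ be a function of the first $r$ coordinates $y$.
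\begin{itemize}
\item If $u=y^A$ with $A\neq0$, then $\Lambda_\mu=1$ when $r=1$ and $\mu^A=1$, and $\Lambda_\mu=0$ otherwise.
\item Let $u=y^A+y^B$, where neither monomial divides the other, and let $e$ be the greatest common divisor of the entries of $A-B$. Then $\Lambda_\mu=-e$ when $r=2$ and $\mu^{|\det(A,B)|/e}=1$, and $\Lambda_\mu=0$ otherwise.
\end{itemize}
\end{itemize}
Property (N3) is the contribution of the open torus to Varchenko's formula \cite{Var}.

We define $\psi_u(\one_S)(x)=\sum_\mu\Lambda_\mu(u,S,x)$, and extend $\psi_u$ linearly to constructible functions with values in any abelian group. Thus $\psi_u(\varphi)(x)$ is the Euler integral of $\varphi$ over the Milnor fibre of $u$ at $x$. It depends only on the values of $\varphi$ near $x$ outside $u^{-1}(0)$. The operator $\psi_u$ commutes with proper push-forward \cite{Ver}.

\subsection{Admissible perturbations}\label{ss:adm}

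Fix $f$. Let $\pi:Y\to\bA^n_k$ be a log resolution of the ideal $f\fm$ which is an isomorphism over $\{f\neq0\}$. Let $E_l$, $l\in J$, be the components of $E=\pi^{-1}\{f=0\}$, and put
\[
N_l=\ord_{E_l}f,\qquad m_l=\ord_{E_l}\fm,\qquad \nu_l=1+\ord_{E_l}K_{Y/\bA^n}.
\]
For $I\subset J$ we write $I'=\{l\in I\mid m_l>0\}$ and $I''=I\setminus I'$. The letter $i$ will always denote an element of $J'$, and $j$ an element of $J''$. The fibre $\pi^{-1}(0)$ is the union of the strata $E_I^\circ$ with $I'\neq\emptyset$. We set
\[
\alpha_l=\frac{\nu_l}{N_l},\qquad \gamma_{ij}=\frac{\nu_i-\alpha_jN_i}{m_i},\qquad
\cA=\{\alpha_l\mid l\in J\},\qquad \Gamma=\{0\}\cup\{\gamma_{ij}\mid i\in J',\ j\in J''\}.
\]
All poles of the zeta functions of $f$ lie in $-\cA$.

We also partition the complex variety $\{f=0\}\setminus\{0\}$ into finitely many smooth connected locally closed subsets $S$. For each $S$ we fix a smooth variety $Y_S$, proper over $\bA^n_\CC$, which contains $S$ as the complement of an snc divisor and on which $\fm$ becomes invertible.

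Let $D\geq2$ be an integer divisible by all $m_i^2$, by all $m_iN_l$, and by all non-zero multiplicities of $\fm$ along divisors of the varieties $Y_S$. Then $D\cA$ and $D\Gamma$ consist of integers. Let $C$ be an integer larger than $n+2$, than all $N_l$, and than $2D\max_{\gamma\in\Gamma}|\gamma|$.

\begin{defn}
A pair $(M,P)$ is \emph{admissible} if $M$ is a positive multiple of $D$ and $P$ is a prime with $P>CM$.
\end{defn}

Fix an admissible pair, a general form $h$ of degree $P$, and put $g=f^M+h$. The forms of degree $P$ generate $\fm^P$. By Bertini's theorem,
\[
\operatorname{div}(h\circ\pi)=P\sum_i m_iE_i+H,
\]
where $H$ is smooth and $E+H$ is snc. The same holds on each $Y_S$. Likewise, $g$ is a general member of a linear system which generates the $\fm$-primary ideal $\fa=(f^M)+\fm^P$. Since $g\in\fm^2$, it has an isolated singularity.

\begin{lem}\label{lem:arith}
\begin{enumerate}
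\item The numbers $\frac\alpha M+\frac\gamma P$, for $(\alpha,\gamma)\in\cA\times\Gamma$, are pairwise distinct, and $0<\frac\alpha M+\frac\gamma P<\frac{2\alpha}M$.
\item If $I'$ and $I''$ are non-empty, then the greatest common divisor of the integers $MN_l-Pm_l$, $l\in I$, is $e_I:=\gcd(m_i\mid i\in I')$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $|\gamma|/P<1/(2DM)$, while $\alpha/M$ is a positive multiple of $1/(DM)$. This gives (1).

For (2), let $e$ be the greatest common divisor in question. As $e_I\mid M$, we have $e_I\mid e$. Take $i\in I'$ and $j\in I''$. Then $e$ divides $MN_j$ and $m_iw$, where $w=P-(M/m_i)N_i$. Since $N_j\mid M$ and $m_i^2\mid M$, each prime factor of $MN_j$ divides $M/m_i$. It differs from $P$, so it does not divide $w$. Hence $e\mid m_i$.
\end{proof}

\begin{lem}\label{lem:local}
Let $y$ be a complex point of $E_I^\circ$, where $I'\neq\emptyset$. Put $A=(MN_l)_{l\in I}$ and $B=(Pm_l)_{l\in I}$. There are analytic coordinates at $y$, among which are equations $y_l$ of the $E_l$ for $l\in I$, such that:
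\begin{itemize}
\item[(a)] if $I''=\emptyset$, then $g\circ\pi=y^A$;
\item[(b)] if $I''\neq\emptyset$ and $y\notin H$, then $g\circ\pi=y^A+y^B$;
\item[(c)] if $I''\neq\emptyset$ and $y\in H$, then $g\circ\pi=y^A+zy^B$, where $z$ is a further coordinate.
\end{itemize}
In cases {\rm(b)} and {\rm(c)}, neither monomial divides the other.
\end{lem}

\begin{proof}
Locally $g\circ\pi=uy^A+zy^B$, where $u$ is a unit and $z$ is either a unit or an equation of $H$. We have $B_i>A_i$ for $i\in I'$, and $A_j>0=B_j$ for $j\in I''$. This proves the last assertion. It also shows that in case (a), $g\circ\pi$ is $y^A$ times a unit, which we absorb into one $y_i$. In case (b), we first absorb $z$ into one $y_i$, and then the resulting coefficient of $y^A$ into one $y_j$. In case (c), only the second step is needed.
\end{proof}

\section{The monodromy of the perturbation}\label{s:mon}

\subsection{Euler characteristics on the resolution}

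For $\lambda\in\CC^\times$, consider the constructible function
\[
\varphi_\lambda=\sum_{l\in J,\ \lambda^{N_l}=1}\pi_*\one_{E_l^\circ}
\]
on $\CC^n$. It vanishes outside $f^{-1}(0)$ and depends only on the order of $\lambda$. By A'Campo's formula \cite{AC}, its value at $x\in f^{-1}(0)$ is $\Lambda_\lambda(f,\CC^n,x)$. Therefore
\begin{equation}\label{eq:phi}
\lambda\notin\Eig(f)\quad\Longrightarrow\quad\varphi_\lambda=0\text{ in a neighbourhood of the origin.}
\end{equation}

\begin{lem}\label{lem:psi}
For every non-empty $K\subset J''$, we have
\[
\psi_h\bigl(\pi_*\one_{E_K^\circ}\bigr)(0)=P\sum_{i\in J'}m_i\,\chi\bigl(E^\circ_{K\cup\{i\}}\setminus H\bigr).
\]
\end{lem}

\begin{proof}
The left-hand side is the integral over $\pi^{-1}(0)$ of $\psi_{h\circ\pi}(\one_{E_K^\circ})$. Let $y\in E_I^\circ$ with $I'\neq\emptyset$. The integrand vanishes at $y$ unless $K\subset I$. In that case, $h\circ\pi$ is a monomial on $E_K$ near $y$. The set $E_K^\circ\setminus H$ is locally defined in $E_K$ by the non-vanishing of $|I\setminus K|$ coordinates, and of one more if $y\in H$. By (N3), the integrand is $Pm_i$ if $I=K\cup\{i\}$ and $y\notin H$, and it is $0$ otherwise.
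\end{proof}

\subsection{The eigenvalues of $g$}

\begin{prop}\label{prop:mon}
If $\mu^{PD}\neq1$, then
\[
\Lambda_\mu(g,\CC^n,0)=\varphi_{\mu^M}(0)-\frac1P\,\psi_h\bigl(\varphi_{\mu^{PM}}\bigr)(0).
\]
\end{prop}

\begin{proof}
We split $\CC^n$ into the origin, the sets $S$ of Subsection \ref{ss:adm}, and $\{f\neq0\}$. The origin contributes nothing. On the closure of $S$ we have $g=h$. On $Y_S$, the divisor of $h$ together with the boundary is snc, and its non-zero multiplicities divide $PD$. So $S$ contributes nothing either, by (N1)--(N3).

By (N2), the contribution of $\{f\neq0\}$ is the integral of $\Lambda_\mu(g\circ\pi,Y\setminus E,y)$ over $y\in\pi^{-1}(0)$. We evaluate the integrand by (N3) in the three cases of Lemma \ref{lem:local}.

In case (a), it is $1$ if $I=\{i\}$ and $\mu^{MN_i}=1$, and $0$ otherwise. These points contribute $\varphi_{\mu^M}(0)$.

In case (c), we separate $z=0$ from $z\neq0$. This gives a monomial in at least two variables and a binomial in at least three, so the integrand is $0$.

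In case (b), the integrand vanishes unless $I=\{i,j\}$. Then $|\det(A,B)|=PMm_iN_j$, and $e=m_i$ by Lemma \ref{lem:arith}(2). Hence these points contribute
\[
-\sum_{j\in J'',\ \mu^{PMN_j}=1}\ \sum_{i\in J'}m_i\,\chi\bigl(E^\circ_{\{i,j\}}\setminus H\bigr).
\]
Away from the origin, only the indices in $J''$ contribute to $\varphi_{\mu^{PM}}$. By Lemma \ref{lem:psi}, the last expression is therefore $-\frac1P\psi_h(\varphi_{\mu^{PM}})(0)$.
\end{proof}

\begin{cor}\label{cor:eig}
Let $\alpha\in\cA$ and $\gamma\in\Gamma$. If $\ee(\alpha)\notin\Eig(f)$, then $\ee\bigl(\frac\alpha M+\frac\gamma P\bigr)\notin\Eig(g)$.
\end{cor}

\begin{proof}
Put $\lambda=\ee(\alpha)$ and $\mu=\ee(\frac\alpha M+\frac\gamma P)$. Then $\lambda\neq1$, and its order divides $D$, so it is prime to $P$. Since $M\gamma\in\ZZ$, we have $\mu^M=\lambda\zeta$ with $\zeta^P=1$, and $\mu^{PM}=\lambda^P\neq1$. In particular $\mu^{PD}\neq1$.

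The numbers $\lambda^P$ and $\lambda$ have the same order, so $\varphi_{\mu^{PM}}=\varphi_\lambda$. If $\zeta=1$, then also $\varphi_{\mu^M}=\varphi_\lambda$. If $\zeta\neq1$, then $P$ divides the order of $\mu^M$ and divides no $N_l$, so $\varphi_{\mu^M}=0$. By \eqref{eq:phi} and Proposition \ref{prop:mon}, we get $\Lambda_\mu(g,\CC^n,0)=0$.

As $g$ has an isolated singularity and $\mu\neq1$, this number is, up to sign, the multiplicity of $\mu$ on the only non-zero reduced cohomology group of the Milnor fibre. At the other points of $\{g=0\}$ the only eigenvalue is $1$.
\end{proof}

\section{The poles of the perturbation}\label{s:poles}

In this section we work in the motivic, the Hodge or the $p$-adic setting. In the last one we exclude the finitely many places at which Proposition \ref{prop:cv} fails for one of the two resolutions used below. For $a,b\geq1$, put
\[
V(a,b)=\vol\{\ord f=a,\ \ord\fm\geq b\}.
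\]
Thus $Z_f(T)=\sum_aV(a,1)T^a$.

\subsection{Some auxiliary results}

\begin{lem}\label{lem:coeff}
Let $a,b$ be positive integers with $1\leq Pb-Ma\leq P-2$. Then the coefficient of $T^{Ma}$ in $(1-q^{-1}T)Z_g(T)$ is $V(a,b)$.
\end{lem}

\begin{proof}
Take a log resolution of $\fa=(f^M)+\fm^P$ which is an isomorphism outside the origin. By Bertini's theorem, the divisor of $g$ on it is the divisor of $\fa$ plus a smooth divisor $G$, and their sum has snc support. Along $G$, the ideal $\fa$ has order $0$, the function $g$ has order $1$, and $\nu=1$. Proposition \ref{prop:cv}, applied to $\fa$ and $(g)$, shows that
\[
\vol\{\ord\fa=o,\ \ord g=o+t\}=q^{1-t}\,\theta_o\qquad(t\geq1),
\]
where $\theta_o$ does not depend on $t$. Put $\vartheta_o=\vol\{\ord\fa=\ord g=o\}$. Then
\[
(1-q^{-1}T)Z_g(T)=\sum_o\Bigl(\vartheta_oT^o+(\theta_o-q^{-1}\vartheta_o)T^{o+1}\Bigr).
\]
Since $\ord\fa=\min(M\ord f,\,P\ord\fm)$, only multiples $o$ of $M$ or of $P$ appear in this sum. By hypothesis, neither $Ma$ nor $Ma-1$ is divisible by $P$. Also $M\nmid Ma-1$. So the coefficient of $T^{Ma}$ is $\vartheta_{Ma}$.

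As $P\nmid Ma$, an arc satisfies $\ord\fa=Ma$ if and only if $\ord f=a$ and $P\ord\fm>Ma$. The last inequality means $\ord\fm\geq b$. On such an arc $\ord h>Ma$, so $\ord g=Ma$. Hence $\vartheta_{Ma}=V(a,b)$.
\end{proof}

\begin{lem}\label{lem:structure}
Let $a_0,b_0\in\ZZ$. There are polynomials $p_{\alpha,\gamma}\in\overline R[x,y]$ of degree less than $n$, indexed by $\cA\times\Gamma$, such that
\[
V(a,b)=\sum_{(\alpha,\gamma)\in\cA\times\Gamma}p_{\alpha,\gamma}(x,y)\,q^{-D(\alpha x+\gamma y)}
\]
whenever $(a,b)=(a_0+Dx,\,b_0+Dy)$ with $x,y\in\ZZ$, $b\geq1$ and $a\geq Cb$.
\end{lem}

\begin{proof}
For a vector $w=(w_l)$ we write $N(w)=\sum N_lw_l$, and define $m(w)$ and $\nu(w)$ in the same way. By Proposition \ref{prop:cv}, applied to $(f)$ and $\fm$,
\[
V(a,b)=q^{-n}\sum_{I'\neq\emptyset}(q-1)^{|I|}[E_I^\circ]\,V_I(a,b),\qquad
V_I(a,b)=\sum_{\substack{w\in\ZZ_{>0}^I\\ N(w)=a,\ m(w)\geq b}}q^{-\nu(w)}.
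\]
It suffices to treat one $V_I$. For $K\subset I$, let $\omega_K(t)$ be the coefficient of $T^t$ in
\[
\prod_{l\in K}\frac{q^{-\nu_l}T^{N_l}}{1-q^{-\nu_l}T^{N_l}} .
\]
This rational function has degree $0$. So for all $t\geq1$, the number $\omega_K(t)$ is a linear combination of terms $t^d\xi^t$, with $d<|K|$ and $\xi^{N_l}=q^{-\nu_l}$ for some $l\in K$. Since $m(w)$ involves only the coordinates in $I'$, we have
\begin{equation}\label{eq:VI}
V_I(a,b)=\omega_I(a)-\sum_{w\in\ZZ_{>0}^{I'},\ m(w)<b}q^{-\nu(w)}\,\omega_{I''}\bigl(a-N(w)\bigr).
\end{equation}
In this sum $N(w)\leq Cm(w)<Cb\leq a$, so the description of $\omega_{I''}$ applies. The sum is therefore a linear combination of terms
\[
a^d\xi^a\sum_{w\in\ZZ_{>0}^{I'},\ m(w)<b}\ \prod_{i\in I'}w_i^{d_i}\kappa_i^{w_i},
\qquad \kappa_i=q^{-\nu_i}\xi^{-N_i},
\]
where $d+\sum d_i<|I''|$ and $\xi^{N_j}=q^{-\nu_j}$ for some $j\in I''$. The inner sum is the coefficient of $U^b$ in
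\[
\frac U{1-U}\prod_{i\in I'}\ \sum_{t\geq1}t^{d_i}\bigl(\kappa_iU^{m_i}\bigr)^t .
\]
This is a rational function of degree at most $0$, whose poles have order at most $1+|I'|+\sum d_i$. For all $b\geq1$, the inner sum is thus a linear combination of terms $b^{d'}\eta^b$. Here $d'\leq|I'|+\sum d_i$, and either $\eta=1$ or $\eta^{m_i}=\kappa_i$ for some $i\in I'$. In the second case $\eta^{m_iN_j}=q^{-m_iN_j\gamma_{ij}}$.

By \eqref{eq:VI}, $V_I(a,b)$ is a linear combination of terms $a^db^{d'}\xi^a\eta^b$ with $d+d'<|I|\leq n$. In each term, $\xi^D=q^{-D\alpha}$ and $\eta^D=q^{-D\gamma}$ for some $\alpha\in\cA$ and $\gamma\in\Gamma$. Substituting $a=a_0+Dx$ and $b=b_0+Dy$ gives the result.
\end{proof}

\subsection{Proof of Main Theorem \ref{main1}}

We take $C$, $D$ and $\Gamma$ from Subsection \ref{ss:adm}, where we saw that $g$ has an isolated singularity. Assertion (2) is Corollary \ref{cor:eig}. We prove (1).

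Since $-\alpha$ is a pole of $Z_f$, some $\xi$ with $\xi^D=q^{-D\alpha}$ occurs in the exponential polynomial $a\mapsto V(a,1)$. The sum of the terms belonging to all such $\xi$ is a non-zero exponential polynomial. Hence it is not identically zero on some class $a_0+D\ZZ$. Apply Lemma \ref{lem:structure} with this $a_0$ and with $b_0=1$. On the class $a_0+D\ZZ$, the sum just considered equals $\sum_\gamma p_{\alpha,\gamma}(x,0)q^{-D\alpha x}$. So there is $\gamma\in\Gamma$ with $p_{\alpha,\gamma}\neq0$.

For $(a,b)=(a_0+Dx,1+Dy)$ we have
\[
Pb-Ma=P-Ma_0+D(Py-Mx).
\]
As $P-2\geq nD$, there are at least $n$ integers $r$ such that $1\leq Pb-Ma\leq P-2$ on the line $Py-Mx=r$. The degree of $p_{\alpha,\gamma}$ is less than $n$, so it does not vanish identically on one of these lines. Since $\gcd(M,P)=1$, this line contains lattice points $(x_1+Pt,\,y_1+Mt)$, $t\in\ZZ$. Along them $a/b$ tends to $P/M>C$. Thus Lemmas \ref{lem:coeff} and \ref{lem:structure} both apply for large $t$.

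Write $(1-q^{-1}T)Z_g(T)=\sum_oz_oT^o$ and $o_1=M(a_0+Dx_1)$. For large $t$ we obtain
\[
z_{o_1+DMPt}=\sum_{(\alpha',\gamma')\in\cA\times\Gamma}q^{-D(\alpha'x_1+\gamma'y_1)}\,p_{\alpha',\gamma'}(x_1+Pt,\,y_1+Mt)\,
\Bigl(q^{-DMP(\frac{\alpha'}M+\frac{\gamma'}P)}\Bigr)^t .
\]
The bases of the exponentials are pairwise distinct by Lemma \ref{lem:arith}(1). Hence $q^{-DMPc}$ occurs in this sequence, where $c=\frac\alpha M+\frac\gamma P$. It follows that some $\xi$ with $\xi^{DMP}=q^{-DMPc}$ occurs in the sequence $(z_o)$. So $(1-q^{-1}T)Z_g$, and with it $Z_g$, has a pole at $T=\xi^{-1}$. This means that $-c$ is a pole of $Z_g$. \qed

\section{The case of the topological zeta function}\label{s:top}

In this section $k=\CC$. We keep the notation of Subsection \ref{ss:adm}, but let the admissible pair vary. We use the variables
\[
\sigma=Ms,\qquad \epsilon=M/P .
\]

\subsection{The explicit formula}

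Let $I\subset J$ with $I'\neq\emptyset$. For real $\sigma>0$ and $0<\epsilon<1/C$, we define three integrals over $w\in\RR_{\geq0}^I$:
\begin{gather*}
J_I^-=\int_{\epsilon N(w)\leq m(w)}\exp\bigl(-\nu(w)-\sigma N(w)\bigr)\,dw,\\
J_I^+=\int_{\epsilon N(w)\geq m(w)}\exp\Bigl(-\nu(w)-\frac\sigma\epsilon m(w)\Bigr)\,dw,\\
J_I^0=\int\exp\bigl(-\nu(w)-\sigma N(w)\bigr)\,\delta\bigl(m(w)-\epsilon N(w)\bigr)\,dw .
\end{gather*}
Here $\delta(L)\,dw$ is the quotient measure $dw/dL$ on the hyperplane $L=0$. If $I''=\emptyset$, we put $J_I^+=J_I^0=0$.

\begin{lem}\label{lem:cones}
The integrals $J_I^-$, $J_I^+$ and $J_I^0$ are rational functions of $(\sigma,\epsilon)$. Their denominators are products of factors $m_i-\epsilon N_i$ and $\sigma+\alpha+\epsilon\gamma$, with $(\alpha,\gamma)\in\cA\times\Gamma$. At $\epsilon=0$ we have
\[
J_I^-=\prod_{l\in I}\frac1{\nu_l+N_l\sigma},\qquad J_I^+=0,\qquad
J_I^0=\begin{cases}\displaystyle\frac1{m_i}\prod_{j\in I''}\frac1{\nu_j+N_j\sigma}&\text{if }I'=\{i\},\ I''\neq\emptyset,\\[2mm]0&\text{otherwise.}\end{cases}
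\]
\end{lem}

\begin{proof}
We may assume $I''\neq\emptyset$. Let $(b_l)$ be the standard basis of $\RR^I$ and put
\[
b_{ij}=\epsilon N_jb_i+(m_i-\epsilon N_i)b_j .
\]
The cone of integration of $J_I^-$ is generated by the $b_i$ and the $b_{ij}$, that of $J_I^+$ by the $b_j$ and the $b_{ij}$, and that of $J_I^0$ by the $b_{ij}$. In the coordinates $(m_i-\epsilon N_i)w_i$ and $\epsilon N_jw_j$, these cones do not depend on $\epsilon$. So they can be triangulated, without new rays, in a way independent of $\epsilon$.

Each simplicial cone contributes a determinant, which is a polynomial in $\epsilon$, divided by the values at its generators of the linear form in the exponent. For $J_I^0$, the determinant is formed with one additional vector $b_i$ and is divided by $m_i-\epsilon N_i$. The values of the linear form at $b_i$, $b_j$ and $b_{ij}$ are, respectively,
\[
N_i(\sigma+\alpha_i),\qquad \nu_j,\qquad m_iN_j(\sigma+\alpha_j+\epsilon\gamma_{ij}).
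\]
This proves the first two assertions.

For $\sigma>0$, the values at $\epsilon=0$ are therefore the limits of the integrals. The limits of $J_I^\pm$ follow by dominated convergence. For $J_I^0$, fix $w''=(w_j)_{j\in I''}$. In the remaining variables, the measure $\delta$ has total mass
\[
\frac{(\epsilon N(w''))^{|I'|-1}}{(|I'|-1)!\,\prod_{i\in I'}(m_i-\epsilon N_i)},
\]
and its support shrinks to the origin as $\epsilon\to0$. Dominated convergence in $w''$ gives the last formula.
\end{proof}

For $I'\neq\emptyset$ the variety $E_I$ is smooth and proper. The divisor $H$ meets it transversally and has class $PL$, where $L$ is the class of $-\sum m_iE_i$. So $\chi(E_I\cap H)=\int_{E_I}c(T_{E_I})\,PL/(1+PL)$. By inclusion--exclusion, there is a polynomial $\chi_I$ such that $\chi(E_I^\circ\setminus H)=\chi_I(P)$ for all $P$ and general $h$. We define a rational function of three independent variables by
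\begin{multline*}
\Xi(\sigma,\epsilon,P)=\sum_{I'\neq\emptyset}\biggl[\chi(E_I^\circ)J_I^-
+\chi_I(P)\Bigl(J_I^+-\frac{\sigma}{\sigma+\epsilon P}\,\frac{e_I^2}{P}\,J_I^0\Bigr)\\
+\bigl(\chi(E_I^\circ)-\chi_I(P)\bigr)\frac{\epsilon P}{\sigma+\epsilon P}\,J_I^+\biggr],
\end{multline*}
where $e_I=\gcd(m_i\mid i\in I')$.

\begin{prop}\label{prop:Xi}
For every admissible pair $(M,P)$ and general $h$ of degree $P$, we have
\begin{align}
\Ztop_{g,0}(s)&=\Xi(Ms,\,M/P,\,P),\label{eq:Xi1}\\
\Xi(\sigma,0,P)&=\Ztop_{f,0}(\sigma)-\frac1{P^2}\,\psi_h\bigl(x\mapsto\Ztop_{f,x}(\sigma)\bigr)(0).\label{eq:Xi2}
\end{align}
\end{prop}

\begin{proof}
We use the Newton polyhedron formula of \cite[Th\'eor\`eme 5.3]{DL92}, whose proof by a toric modification applies unchanged to a monomial form $\omega=\prod y_l^{\nu_l-1}dy$. For a binomial as in (N3) and $s>0$, it reads
\begin{multline}\label{eq:binom}
\Ztop_0(y^A+y^B,\omega;s)=\int\exp\bigl(-\nu(w)-s\min(A\cdot w,B\cdot w)\bigr)\,dw\\
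-\frac{s}{s+1}\,e^2\int\exp\bigl(-\nu(w)-sA\cdot w\bigr)\,\delta\bigl((A-B)\cdot w\bigr)\,dw,
\end{multline}
the integrals being over $\RR^r_{\geq0}$. The first term comes from the two vertices and the second from the compact edge. One factor $e$ is the lattice length of this edge. The other converts $\delta$ into the lattice measure on the dual cone.

We apply \eqref{eq:fubini} to $\pi$, and compute the integrand in the three cases of Lemma \ref{lem:local}. In case (a) it is $J_I^-$. In case (b) we have $(B-A)\cdot w=P(m(w)-\epsilon N(w))$. So \eqref{eq:binom} and Lemma \ref{lem:arith}(2) give
\[
J_I^-+J_I^+-\frac s{s+1}\,\frac{e_I^2}P\,J_I^0 .
\]
In case (c) there is an additional variable $w_0$, dual to $z$, with $\nu_0=1$, and $e=1$. We integrate over $w_0$ first, leaving aside the factor $\exp(-\nu(w))$. Put $d=(A-B)\cdot w$. If $d<0$, the result is $\exp(-sA\cdot w)$. If $d>0$, it is
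\[
\exp(-sB\cdot w)\Bigl(\frac{1-\exp(-(s+1)d)}{s+1}+\Bigl(1-\frac s{s+1}\Bigr)\exp(-(s+1)d)\Bigr)=\frac{\exp(-sB\cdot w)}{s+1}.
\]
So the integrand in case (c) is $J_I^-+J_I^+/(s+1)$. Since $s=\sigma/(\epsilon P)$, this proves \eqref{eq:Xi1}.

By Lemma \ref{lem:cones},
\[
\Xi(\sigma,0,P)=\Ztop_{f,0}(\sigma)-\frac1P\sum_{\emptyset\neq K\subset J''}\ \sum_{i\in J'}m_i\,\chi\bigl(E^\circ_{K\cup\{i\}}\setminus H\bigr)\prod_{j\in K}\frac1{\nu_j+N_j\sigma}.
\]
For $x\neq0$ we have $\Ztop_{f,x}(\sigma)=\sum_K\pi_*\one_{E_K^\circ}(x)\prod_{j\in K}(\nu_j+N_j\sigma)^{-1}$, with $K$ as above. Hence \eqref{eq:Xi2} follows from Lemma \ref{lem:psi}.
\end{proof}

\begin{remark}
In Example \ref{ex}, the classical formula for a curve with one Puiseux pair gives
\[
\Ztop_{g,0}(\sigma/M)=\frac{P+MN-\sigma/(\sigma+M)}{PN\sigma+P+MN}.
\]
At $M=0$ this becomes $(1-1/P)/(1+N\sigma)$. This agrees with \eqref{eq:Xi2}, since the Milnor fibre of $h$ meets the line $x_2=0$ in $P$ points.
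\end{remark}

\subsection{Transfer of a pole}

For $\alpha\in\QQ$, let $\cP_\alpha(x)$ be the polar part of $\Ztop_{f,x}$ at $-\alpha$. It is a constructible function of $x\in\CC^n$.

\begin{prop}\label{prop:top}
Suppose that, near the origin, $\cP_\alpha$ is a non-zero constant on a smooth subvariety $\Sigma$ through the origin and vanishes outside $\Sigma$. Then there are admissible pairs $(M,P)$, with $M$ arbitrarily large, and $\gamma\in\Gamma$, such that $-\bigl(\frac\alpha M+\frac\gamma P\bigr)$ is a pole of $\Ztop_{g,0}$ for general $h$.
\end{prop}

\begin{proof}
Note that $\alpha\in\cA$. Let $d=\dim\Sigma$. If $d>0$ and $h$ is general, then the initial form of $h|_\Sigma$ has degree $P$ and an isolated critical point, so $h|_\Sigma$ has Milnor number $(P-1)^d$. Hence $\psi_h(\one_\Sigma)(0)=1-(1-P)^d$, and this also holds for $d=0$. By \eqref{eq:Xi2}, the polar part of $\Xi(\sigma,0,P)$ at $\sigma=-\alpha$ is
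\[
\Bigl(1-\frac{1-(1-P)^d}{P^2}\Bigr)\cP_\alpha(0).
\]
The polynomial $P^2-1+(1-P)^d$ is non-zero for every $d\geq0$. So this polar part is non-zero for large primes $P$.

Write $\Xi=Q/\Delta$ with coprime polynomials $Q,\Delta$ in $\sigma,\epsilon,P$. By Lemma \ref{lem:cones}, the irreducible factors of $\Delta$ are among
\[
P,\qquad\sigma+\epsilon P,\qquad m_i-\epsilon N_i,\qquad \sigma+\alpha'+\epsilon\gamma\quad(\alpha'\in\cA,\ \gamma\in\Gamma).
\]
At $\epsilon=0$ and $\sigma=-\alpha$, with $P\neq0$, only those of the last type with $\alpha'=\alpha$ vanish. Therefore $\sigma+\alpha+\epsilon\gamma$ divides $\Delta$ for some $\gamma\in\Gamma$. Then $Q(-\alpha-\epsilon\gamma,\epsilon,P)$ is a non-zero polynomial in $(\epsilon,P)$.

For any $M_0$, the admissible pairs with $M\geq M_0$ are Zariski dense in the plane, and so are the corresponding points $(M/P,P)$. Choose one at which this polynomial does not vanish. By \eqref{eq:Xi1}, the function $\Ztop_{g,0}$ has a pole at $Ms=-\alpha-\gamma M/P$.
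\end{proof}

\section{The reduction to isolated singularities}\label{s:end}

\subsection{Proof of Main Theorem \ref{main2}}

Only the implication from (2) to (1) needs a proof. Assume (2), and suppose that $-\alpha$ is a pole for $f$ with $\ee(\alpha)\notin\Eig(f)$.

In the motivic, Hodge and $p$-adic cases, take $g$ as in Main Theorem \ref{main1}, with $M>2\max\cA/c_0$. This choice does not depend on the place. By that theorem and Lemma \ref{lem:arith}(1), the zeta function of $g$ has a pole $-c\in(-c_0,0)$ with $\ee(c)\notin\Eig(g)$. In the motivic and Hodge cases this contradicts (2). In the $p$-adic case it shows that such an $\alpha$ exists at only finitely many places.

In the topological case, choose a neighbourhood $\Omega$ of the origin at no point of which $\ee(\alpha)$ is a monodromy eigenvalue of $f$. The closure $\Sigma$ of the constructible set $\{\cP_\alpha\neq0\}$ contains the origin. On a dense open subset of $\Sigma$, the variety $\Sigma$ is smooth and $\cP_\alpha$ is locally constant and non-zero. This subset meets $\Omega$. Translate one of its points in $\Omega$ to the origin, and make the choices of Subsection \ref{ss:adm} there. We still have $\ee(\alpha)\notin\Eig(f)$. Proposition \ref{prop:top} and Lemma \ref{lem:arith}(1) give a polynomial $g$ with an isolated singularity and a pole $-c\in(-c_0,0)$, where $c=\frac\alpha M+\frac\gamma P$. By Corollary \ref{cor:eig}, $\ee(c)\notin\Eig(g)$. This contradicts (2). \qed

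\subsection{Proof of Corollary \ref{cor:global}}

Main Theorem \ref{main2} applies at each algebraic point of $f^{-1}(0)$, but the excluded places depend on the point. We have to make them uniform.

Fix an embedded resolution $\rho$ of $f$ over $k$, with components $B_l$ and numerical data $(N_l,\nu_l)$. Let $\alpha$ be one of the finitely many ratios $\nu_l/N_l$, and suppose that $\ee(\alpha)$ is not a monodromy eigenvalue at any point. By Denef's formula \cite{Den87,DenBour}, the following holds at every place of a finite extension of $k$ whose residue characteristic lies outside a fixed finite set. For $\bar x\in\FF_q^n$, the integral of $|f|^s$ over the residue class $\bar x$ is
\[
Z_{\bar x}=q^{-n}\sum_In_I(\bar x)\prod_{l\in I}\frac{(q-1)T^{N_l}}{q^{\nu_l}-T^{N_l}},\qquad T=q^{-s},
\]
where $n_I(\bar x)$ is the number of $\FF_q$-points of the reduction of $B_I^\circ$ above $\bar x$. It suffices to show that, for almost all places of $k$, no $Z_{\bar x}$ has the pole $-\alpha$.

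Bring the sum to the common denominator $\prod_l(T^{N_l}-q^{\nu_l})$. The pole $-\alpha$ is absent exactly when the numerator is divisible by the product of the factors with $\nu_l/N_l=\alpha$. This product is monic in $T$. So the condition is a finite system of equations
\[
\tau(\bar x):=\sum_Ic_I(q)\,n_I(\bar x)=0,
\]
where the $c_I$ are fixed polynomials with integer coefficients. Consider one such equation. By Grothendieck's trace formula, $\tau$ is the Frobenius trace function of a virtual constructible $\ell$-adic sheaf $\mathcal F$ on $\bA^n$ over $\cO_k[1/b]$, for some integer $b$. After replacing $b$ by a multiple, we can partition $\bA^n$ into finitely many locally closed subschemes, smooth over $\cO_k[1/b]$, on which the terms of $\mathcal F$ are lisse.

Let $k'$ be a finite extension of $k$ and let $x\in\bA^n(k')$. By Main Theorem \ref{main2}, applied over $k'$ at the point $x$, the function $\tau$ vanishes at the reduction of $x$ for almost all places of $k'$. (If $f(x)\neq0$, this is trivial.) By Chebotarev's density theorem, the character of the virtual Galois representation $\mathcal F_x$ is identically zero.

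Now let $v\nmid b$ be a place of $k$ and let $\bar x\in\FF_q^n$. By smoothness, $\bar x$ lifts within its stratum to a point with values in the henselization of $\cO_k$ at $v$. This lift $x$ is defined over a number field $k'$, and it reduces to $\bar x$ at a place of $k'$ with residue field $\FF_q$. Since $\mathcal F$ is lisse on the stratum, $\tau(\bar x)$ is a value of the character of $\mathcal F_x$. Hence $\tau(\bar x)=0$. \qed

\end{document}
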